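\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=.85in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\dt}{\partial_t}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\sw}{\mathscr W}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathsf L}
\newcommand{\PP}{\mathsf P}
\newcommand{\NN}{\mathsf N}
\newcommand{\oH}{\mathring H}
\newcommand{\ut}{\underline t}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\tn}[1]{{\vert\kern-.25ex\vert\kern-.25ex\vert#1\vert\kern-.25ex\vert\kern-.25ex\vert}}
\newcommand{\br}[1]{\langle#1\rangle}
\DeclareMathOperator{\dv}{div}
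\DeclareMathOperator{\re}{Re}

\title[Contact lines at the Sobolev threshold]{Stability of contact lines in fluids: the Sobolev threshold in two and three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a Navier--Stokes fluid that partly fills a container in $\R^d$, $d\in\{2,3\}$, with surface tension, Navier slip, and a dynamic law for the contact line. We prove that every capillary equilibrium with positive second variation is exponentially stable, for any smooth container and any contact angle in $(0,\pi)$. Global solutions are constructed for velocities small in $H^{d/2+\ep}$ and surface perturbations small in $H^{(d+1)/2+\ep}$, for any $\ep>0$. No compatibility conditions are imposed, and the solutions decay at every rate below the spectral gap. In three dimensions only a priori estimates were known. Neither Sobolev threshold can be lowered: in particular, smooth velocities that are arbitrarily small in $H^r$, $r<d/2$, destroy $C^1$ closeness to equilibrium in an arbitrarily short time. Smooth families of equilibria, such as the translates of a drop, are also treated.
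\end{abstract}

\maketitle

\section{Introduction}

\subsection{Equations of motion}

A viscous incompressible fluid of unit density occupies a bounded domain $\Omega(t)$ inside a container $\mathcal V\subset\R^d$, where $d\in\{2,3\}$. Its boundary consists of the free surface $\Sigma(t)\subset\mathcal V$, the wetted wall $\Sigma_w(t)\subset\p\mathcal V$, and the contact line $\Gamma(t)$ along which they meet. We write $\nu$ for the outer unit normal, $H=\dv_{\Sigma(t)}\nu$ for the mean curvature, and $\omega$ for the contact angle measured through the fluid. Let $\mathsf n$ be the unit normal to $\Gamma(t)$ within the wall, pointing to the dry side, and let $\mathsf v$ be the speed of $\Gamma(t)$ in that direction. With $\mathbb Du=\nabla u+\nabla u^T$ and $S=PI-\mu\mathbb Du$, the equations are
\begin{equation}\label{ns}
\begin{cases}
\dt u+u\cdot\nabla u+\dv S=0,\quad \dv u=0&\text{in }\Omega(t),\\
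S\nu=(G+\sigma H)\nu,\quad\text{normal speed of }\Sigma(t)=u\cdot\nu&\text{on }\Sigma(t),\\
u\cdot\nu=0,\quad(S\nu-\beta u)_{\tan}=0&\text{on }\Sigma_w(t),\\
\sw(\mathsf v)=\sigma_w-\sigma\cos\omega&\text{on }\Gamma(t).
\end{cases}
\end{equation}
The viscosity $\mu$, surface tension $\sigma$ and slip coefficient $\beta$ are positive, and the wetting coefficient satisfies $|\sigma_w|<\sigma$. The potential $G$ is smooth; gravity is $G=gx_d$. The response function $\sw$ is an increasing diffeomorphism of $\R$ with $\sw(0)=0$, of class $C^2$ if $d=2$ and $C^\infty$ if $d=3$. For $d=2$, gravity, and a vessel with vertical sides, \eqref{ns} is the system of Guo and Tice \cite{GT}.

The potential energy, its first variation, and the viscous form are
\begin{gather*}
E=\sigma|\Sigma(t)|+\int_{\Omega(t)}G-\sigma_w|\Sigma_w(t)|,\qquad
\delta E[\varphi]=\sigma\int_{\Sigma(t)}\dv_{\Sigma(t)}\varphi+\int_{\Omega(t)}\varphi\cdot\nabla G-\sigma_w\int_{\Gamma(t)}\varphi\cdot\mathsf n,\\
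a_t(u,\varphi)=\frac\mu2\int_{\Omega(t)}\mathbb Du:\mathbb D\varphi+\beta\int_{\Sigma_w(t)}u\cdot\varphi .
\end{gather*}
Testing \eqref{ns} with a solenoidal field $\varphi$ tangent to the wall gives the weak form
\begin{equation}\label{weak}
\frac d{dt}\int_{\Omega(t)}u\cdot\varphi-\int_{\Omega(t)}u\cdot(\dt+u\cdot\nabla)\varphi+a_t(u,\varphi)+\delta E[\varphi]+\int_{\Gamma(t)}\sw(\mathsf v)\,\varphi\cdot\mathsf n=0.
\end{equation}
Since $\mathsf v\sw(\mathsf v)\ge0$, the choice $\varphi=u$ shows that regular solutions obey
\begin{equation}\label{energy}
\tfrac12\norm{u(t)}_{L^2}^2+E(t)+\int_0^ta_\tau(u,u)\,d\tau\le\tfrac12\norm{u(0)}_{L^2}^2+E(0).
\end{equation}

\subsection{Equilibria}

A domain $\Omega$, with boundary parts $\Sigma,\Sigma_w,\Gamma$, is an equilibrium if $G+\sigma H$ is constant on $\Sigma$ and $\sigma\cos\omega=\sigma_w$ on $\Gamma$; see \cite{Finn}. We fix an equilibrium and make two standing assumptions.
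\begin{enumerate}
\item $\overline\Sigma$ is a smooth, compact, connected hypersurface with boundary $\Gamma\ne\varnothing$, and $0<\omega<\pi$.
\item The wall is smooth near $\Gamma$. Along the rest of $\Sigma_w$ it is $C^2$ if $d=2$ and smooth if $d=3$.
\end{enumerate}

The flow of a field transversal to $\Sigma$ and tangent to the wall gives collar coordinates $(y,\zeta)\in\overline\Sigma\times(-4\ell,4\ell)$. In them the fluid is $\{\zeta<0\}$ and the wall is $\{y\in\Gamma\}$. After reparametrizing $\zeta$ we have $dx=dy\,d\zeta$, where $dy$ is the area element of $\Sigma$. Near $\Gamma$ we write $y=(y_1,\theta)$, where $\Gamma=\{y_1=0\}$ and $\theta$ runs along $\Gamma$; the variable $\theta$ is absent if $d=2$.

Let $\Omega_\eta$ be the domain with free surface $\{\zeta=\eta(y)\}$. Its volume is $|\Omega|+\int_\Sigma\eta$, so we work with functions of mean zero, and we denote the corresponding Sobolev spaces by $\oH^r$. Up to a constant, the energy of $\Omega_\eta$ is
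\[
E(\eta)=\int_\Sigma L(y,\eta,\nabla\eta)+\int_\Gamma l(y,\eta)
\]
with $L$ and $l$ smooth. On $\oH^1(\Sigma)$ we have $E'(0)=0$, and $Q=E''(0)$ is the classical second variation
\begin{equation}\label{Q}
Q(\eta,\phi)=\int_\Sigma\big(\sigma\nabla\eta\cdot\nabla\phi+Q_\Sigma\,\eta\phi\big)+\int_\Gamma Q_\Gamma\,\eta\phi,
\end{equation}
with smooth coefficients $Q_\Sigma,Q_\Gamma$. We always assume $Q\ge0$ on $\oH^1(\Sigma)$, and we write $Q>0$ if its kernel is trivial. In the vertical vessels of \cite{GT,GTY} the condition $Q>0$ is automatic, since $E$ has positive definite second derivative as a function of the height.

\subsection{Previous work}

The contact law in \eqref{ns} is of the type proposed by Ren and E \cite{RE}. For two-dimensional Stokes flow, Guo and Tice \cite{GT18} proved decay estimates and Zheng and Tice \cite{ZT} constructed local solutions. For two-dimensional Navier--Stokes flow, Guo and Tice \cite{GT} proved a priori exponential decay, and Guo, Tice, Wu, Yang and Zheng \cite{GTWYZ} constructed the solutions. These last two papers require the solution and its first two time derivatives to be small at $t=0$, which forces compatibility conditions on the data. Two-dimensional drops are studied in \cite{TW,Y1,Y2}.

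In three dimensions, Guo, Tice and Yang \cite{GTY} recently proved a priori decay in a vertical vessel. Their energy contains at least four time derivatives, and they leave the construction of solutions open. They exploit derivatives along the contact line, and we use the same direction, with only slightly more than half a derivative. Yang \cite{Y3} studies the kernel of $Q$ for three-dimensional sessile drops.

For fixed contact angles we mention \cite{Sch,Wat} at the angle $\pi/2$, and the work of Gnann, Kn\"upfer, Lam, Masmoudi and Sauer \cite{GKLMS} on Stokes flow at small angles. The latter suggests that time weights could remove the compatibility conditions in that model.

\subsection{Problem reformulation}

For a function $\eta$ on $\Sigma$ we define an extension $\PP\eta$ as follows. Extend $\eta$ to the double $\tilde\Sigma$ of $\Sigma$ by a higher order reflection and a cutoff in $y_1$. Then extend it harmonically to $\tilde\Sigma\times(-2\ell,0)$, with zero data at the bottom. Finally, multiply by a cutoff in $\zeta$ supported in $\{\zeta\ge-\ell\}$. The map $\PP:H^{r-1/2}(\Sigma)\to H^r(\Omega)$ is bounded for $1\le r\le3$.

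Let $\Phi(y,\zeta)=(y,\zeta+\PP\eta)$ in the collar, and let $\Phi$ be the identity elsewhere. It is a diffeomorphism of $\Omega$ onto $\Omega_\eta$ when $\PP\eta$ is small in $C^1$. As in \cite{Beale,GT}, we use the Piola transform
\[
J=\det\nabla\Phi,\qquad M=J^{-1}\nabla\Phi,\qquad u\circ\Phi=Mv=:\mathbf v,\qquad\varphi\circ\Phi=Mw=:\mathbf w.
\]
It preserves solenoidality, tangency and fluxes. Put $v_\nu=v\cdot\nu|_\Sigma$ and
\[
V=\{v\in H^1(\Omega):\dv v=0,\ v\cdot\nu=0\text{ on }\Sigma_w\},\quad V_0=\{v\in V:v_\nu=0\},\quad V_1=\{v\in V:v_\nu\in H^1(\Sigma)\}.
\]
Because $dx=dy\,d\zeta$, the kinematic condition becomes exactly linear:
\begin{equation}\label{kin}
\dt\eta=v_\nu,\qquad z=v_\nu|_\Gamma\qquad(t>0).
\end{equation}
We keep $z$ as a separate unknown, since $z(0^+)$ will in general differ from the trace of $v_\nu(0)$. For time-independent $w\in V_1$, the identity \eqref{weak} becomes
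\begin{multline}\label{pulled}
\frac d{dt}\int_\Omega J\mathbf v\cdot\mathbf w+\int_\Omega\Big(J(\nabla_\Phi\mathbf v)(\mathbf v-\dt\Phi)\cdot\mathbf w-\mathbf v\cdot(\nabla\dt\Phi)w\Big)+\frac\mu2\int_\Omega J\,\mathbb D_\Phi\mathbf v:\mathbb D_\Phi\mathbf w\\
+\beta\int_{\Sigma_w}J|\nabla\Phi^{-T}\nu|\,\mathbf v\cdot\mathbf w+E'(\eta)w_\nu+\int_\Gamma W(y,\eta,\nabla_\Gamma\eta,z)\,w_\nu=0.
\end{multline}
Here $\nabla_\Phi f=\nabla f(\nabla\Phi)^{-1}$, the operator $\mathbb D_\Phi$ is the corresponding symmetric gradient, and $\dt\Phi=(\p_\zeta\circ\Phi)\PP v_\nu$. The function $W$ equals $c_1\sw(c_2z)$, where $c_1,c_2$ are smooth positive functions of $(y,\eta,\nabla_\Gamma\eta)$. In particular $\kappa=\p_zW(y,0,0,0)$ is positive. The construction of solutions uses only this form of $W$. It therefore also covers the variant in \cite{GTY}, where $\mathsf v$ is the vertical speed.

All pairings $(\cdot,\cdot)$ below are bilinear $L^2$ pairings. Let $a$ be the form $a_t$ on $\Omega$. For $U=(v,\eta,z)$ and $F=(F^0,F^1,F^2,F^3)$, set
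\[
\mathfrak b(U,w)=a(v,w)+Q(\eta,w_\nu)+(\kappa z,w_\nu)_\Gamma,\qquad F[w]=\br{F^1,w}+(F^2,\nabla w_\nu)_\Sigma+(F^3,w_\nu)_\Gamma .
\]
Moving the terms of order at least two to the right puts \eqref{pulled} in the form
\begin{equation}\label{lin}
\frac d{dt}(v-F^0,w)+\mathfrak b(U,w)=F[w]\quad\text{for all }w\in V_1,\qquad F=N(U).
\end{equation}
For instance, $N^0(U)=(I-JM^TM)v$. By a \emph{solution} we mean a triple $U$ that satisfies \eqref{kin} and \eqref{lin} in the sense of distributions in time.

\section{Main results and discussion}

\subsection{Norms and other notation}

We fix $0<s\le\min\{s_0,1/8\}$, where $s_0$ comes from Lemma \ref{slip}. Constants in $\ls$ may depend on the equilibrium, the physical parameters, $s$, and the decay rates. For $r>0$ we let $H^{-r}$ denote the dual of $H^r$.

\emph{Norms at scale $h$.} For $0\le h\le1$ let $\norm f_{r,h}=\norm f_{H^r}+h^s\norm f_{H^{r+s}}$. To the sets $\Omega,\Sigma,\Gamma$ we attach the numbers $n=2,1,0$, which are their dimensions transverse to $\Gamma$. For $h>0$ put
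\[
|f|_h=\norm f_{n/2,h}+h^{-1/2}\norm f_{L^2}\quad\text{on $\Omega$ and $\Sigma$},\qquad|f|_h=\norm f_{0,h}\quad\text{on }\Gamma,
\]
and define
\[
\norm U_{X,h}=|v|_h+|\eta|_h+|\nabla\eta|_h+|z|_h,\qquad
\norm F_{Y,h}=h^{-1/2}\norm{F^0}_{L^2}+\norm{F^1}_{-1,h}+|F^2|_h+|F^3|_h .
\]
Each of these families of norms satisfies
\begin{equation}\label{mod}
(h/h')^s\norm\cdot_{h'}\le\norm\cdot_h\le(h'/h)^{1/2}\norm\cdot_{h'}\qquad(0<h\le h'\le1).
\end{equation}

\emph{Tangential regularity.} If $d=3$, fix finitely many smooth fields $Z_j$ on $\overline\Omega$, tangent to $\Sigma$ and to $\Sigma_w$, with no common zero. We choose them so that on $\{\zeta\ge-2\ell\}$ they are fields on $\overline\Sigma$ independent of $\zeta$, each equal to $\p_\theta$ or to $0$ in the strip used for the reflection. Let $T_\tau$ denote composition with the time $\tau$ flow of any one of them. With $k=1/2+s$, every spatial norm has the variant
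\[
\norm f^\sharp=\norm f+\max_j\sup_{0<|\tau|\le1}|\tau|^{-k}\norm{T_\tau f-f}.
\]
If $d=2$ we set $\norm f^\sharp=\norm f$. By interpolation, for $\ep\ge2s$,
\begin{equation}\label{data}
\norm{v_0}^\sharp_{H^{1+s}}+\norm{\eta_0}^\sharp_{H^{3/2+s}}\ls\mathcal I:=\norm{v_0}_{H^{d/2+\ep}(\Omega)}+\norm{\eta_0}_{H^{(d+1)/2+\ep}(\Sigma)}.
\end{equation}

\emph{Norms in time.} Let $\ut=\min\{t,1\}$ and $\rho(t)=(1+\log(1/\ut))^{-1/2}$. For a family $\norm\cdot_h$ and $\gamma\in\R$, define
\begin{multline}\label{timenorm}
\tn f_\gamma=\norm{f(0)}_1+\sup_{0<t\le1}\frac{\norm{f(t)-f(0)}_t}{\rho(t)}+\sup_{t\ge1}e^{\gamma t}\norm{f(t)}_1\\
+\sup_{t>0}\ \sup_{0<h\le\ut/2}\frac{e^{\gamma t}\norm{f(t)-f(t-h)}_h}{\rho(t)(h/\ut)^{2s}}.
\end{multline}
On an interval $[0,T)$ the suprema are restricted to $t<T$. The families $\norm\cdot^\sharp_{X,h}$ and $\norm\cdot^\sharp_{Y,h}$ give Banach spaces $\X_\gamma$ and $\Y_\gamma$. In $\X_\gamma$ we also require $v(t)\in V$ and $\int_\Sigma\eta(t)=0$.

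\emph{The spectral gap.} Call $\lambda\in\mathbb C$ an eigenvalue if \eqref{kin} and \eqref{lin} with $F=0$ have a solution $e^{\lambda t}U\ne0$ with $v\in V$ and $\eta\in\oH^1$. Let $\gamma_*$ be the infimum of $-\re\lambda$ over the nonzero eigenvalues. We will see that $\gamma_*>0$.

\subsection{Main results and discussion}

The first theorem gives global existence and decay.

\begin{thm}\label{main}
Assume $Q>0$. Let $\ep>0$, $s\le\ep/2$ and $0<\gamma<\gamma_*$. There are $\delta,\delta_0,C>0$ such that the following hold whenever $v_0\in V$, $\int_\Sigma\eta_0=0$, and the quantity $\mathcal I$ in \eqref{data} is at most $\delta$.
\begin{enumerate}
\item There is a global solution with $(v,\eta)(0)=(v_0,\eta_0)$ and $\tn U_\gamma\le C\mathcal I$. It depends on the data in a Lipschitz manner. In particular, for all $t>0$,
\begin{equation}\label{decay}
\norm v_{H^1\cap L^\infty}+\norm\eta_{H^{3/2}\cap C^1}+\ut^{\,s}\big(\norm v_{H^{1+s}}+\norm\eta_{H^{3/2+s}}\big)\le Ce^{-\gamma t}\mathcal I .
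\end{equation}
The contact law holds at every point of $\Gamma(t)$ for $t>0$.
\item Any solution on an interval $[0,T)$ with the same data and $\tn U_0\le\delta_0$ coincides with this one.
\item If $\sw\in C^\infty$, then $U$ is smooth in $t>0$. For each $j$, the pair $t^j\dt^j(v,\eta)$ obeys \eqref{decay} with a constant $C_j$.
\end{enumerate}
The estimate \eqref{decay} is false for every $\gamma>\gamma_*$.
\end{thm}

For small $\mathcal I$, the norm of $v_0$ in $H^{d/2+\ep}(\Omega)$ is comparable to that of $u_0$ in $H^{d/2+\ep}(\Omega_{\eta_0})$, since $\Phi\in H^{d/2+1+\ep}$ (we may take $\ep\le1/4$). The data need not satisfy the stress conditions, the slip condition, or the contact law.

The second theorem allows $Q$ to have a kernel that is explained by nearby equilibria.

\begin{thm}\label{family}
Let $\sw\in C^\infty$ and $\K=\ker Q$. Suppose there is a smooth map $c\mapsto\mathfrak e(c)\in C^\infty(\overline\Sigma)$, defined near $0\in\K$, such that $\mathfrak e(c)=c+O(|c|^2)$ and each $\Omega_{\mathfrak e(c)}$ is an equilibrium of volume $|\Omega|$. Then for $\ep,s,\gamma$ and small data as in Theorem \ref{main}, there are a global solution and $c\in\K$ with
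\[
|c|+\tn{U-(0,\mathfrak e(c),0)}_\gamma\ls\mathcal I.
\]
The solution is unique in the sense of Theorem \ref{main}(2).
\end{thm}

This gives the nonlinear stability of a sessile drop, in two or three dimensions, whenever $Q\ge0$ and $\K$ consists of the horizontal translations; see \cite{Y3} for that condition.

The threshold $(d+1)/2$ for the surface cannot be lowered, or even reached, since $H^{(d+1)/2}(\Sigma)$ does not embed in $C^1$. The threshold $d/2$ for the velocity is forced by the dynamics.

\begin{thm}\label{break}
Assume $Q>0$ and $0\le r<d/2$. There is $\delta_1>0$ with the following property. For every $\epsilon>0$ there are a time $T\le\epsilon$ and a smooth $u_0\in V$ with $\norm{u_0}_{H^r}\le\epsilon$ such that no weak solution with data $(u_0,\Omega)$ satisfies both \eqref{energy} and $\norm{\eta(t)}_{C^1}\le\delta_1$ on $[0,T]$.
\end{thm}

Here a weak solution is any solenoidal $u\in L^\infty_tL^2\cap L^2_tH^1$, tangent to the wall, that satisfies the kinematic condition, the contact law, and the time-integrated form of \eqref{weak} for smooth $\varphi$. Thus small physical energy does not keep the surface $C^1$ close to equilibrium, even if it starts exactly there.

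Compared with \cite{GT,GTWYZ}, Theorem \ref{main} removes every hypothesis on time derivatives of the data, identifies the decay rate, and allows general containers. When $s$ is small, the solutions of those papers lie in the uniqueness class. Indeed, they are small in $L^\infty_t(H^{1+\epsilon}\times H^{3/2+\epsilon})$ for some $\epsilon>0$ and in $\mathrm{Lip}_t(L^2\times H^1)$, and one interpolates. For $d=3$ the theorem provides global solutions, whose existence is left open in \cite{GTY}. We do not reprove the $W^{2,q}$ bounds of these papers. We also do not decide the borderline case in which $u_0$ is small in $H^{d/2}$ and $\eta_0$ is more regular.

\subsection{Technical overview and layout of paper}

We estimate the linearized problem after a Laplace transform, at the capillary length scale $h=1/|\lambda|$. At this scale the energy estimate already controls $\dt\eta$ in $H^{1/2+s}$. An arbitrarily small elliptic gain then suffices, and such a gain follows from interpolation theory without computing corner exponents.

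Incompatible data produce an initial layer. The speed of the contact line jumps at $t=0$, and the fluid follows it through a profile that is logarithmic over a range of scales down to $t$. This profile has $H^1$ norm of order $\rho(t)$. Products of such functions lose exactly a factor $1/\rho(t)$, so the norm \eqref{timenorm} closes. The same logarithm is behind Theorem \ref{break}.

We borrow several general ideas: operator pencils for viscous capillary fluids \cite{KK}, weighted H\"older estimates for sectorial problems \cite{Lun}, Angenent's parameter trick \cite{Ang}, and the notion of a normally stable equilibrium \cite{PSZ}.

Section \ref{tools} collects basic tools. Sections \ref{resolvent} and \ref{evolution} treat the linear problem, and Section \ref{nonlinear} the nonlinearity. Theorems \ref{main} and \ref{family} are proved in Section \ref{global}, and Theorem \ref{break} in Section \ref{breakdown}. The appendix contains the product, composition and multiplier estimates.

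\section{Basic tools}\label{tools}

\subsection{Commutators and smoothing}

Multiplication by a smooth function, differentiation, the traces on $\Sigma,\Sigma_w,\Gamma$, and the adjoints of these operators all commute with $T_\tau$ up to an operator of the same kind with coefficients $O(\tau)$. The bounds for these operators therefore hold in the $\sharp$ norms as well.

The same is true of $\PP$. The reflection and the cutoffs commute with $T_\tau$ by the choice of the $Z_j$. If $f$ is harmonic, then $T_\tau f$ differs from the harmonic function with the same boundary values by the solution of a Dirichlet problem with source $[\Delta,T_\tau]f$. This source is $O(\tau)\norm f_{H^r}$ in $H^{r-2}$. We use these facts without further comment.

We write $S_\epsilon$ for extension, mollification at scale $\epsilon$, and restriction, on $\Omega$ or $\Sigma$. For $0\le r\le r'\le2$,
\[
\norm{S_\epsilon f}_{H^{r'}}\ls\epsilon^{r-r'}\norm f_{H^r},\qquad\norm{f-S_\epsilon f}_{H^r}\ls\epsilon^{r'-r}\norm f_{H^{r'}}.
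\]

\subsection{A solenoidal lift and a logarithmic corrector}

Let $\Lambda$ be the square root of the Neumann Laplacian on mean-zero functions on $\Sigma$. Let $\chi\in C_c^\infty(\R)$ have small support and equal $1$ near $0$. In the collar put
\[
\LL\phi=\chi(\zeta\Lambda)\phi\;\p_\zeta+\nabla_y\Lambda^{-1}\chi'(\zeta\Lambda)\phi .
\]
This field is solenoidal, tangent to the wall, and supported in the collar, and $(\LL\phi)_\nu=\phi$. Expanding in eigenfunctions gives $\norm{\LL\phi}_{H^r}\ls\norm{\Lambda^{r-1/2}\phi}_{L^2}$ for $r=0$ and $r=2$, and hence in between. So
\begin{equation}\label{lift}
\norm{\LL\phi}_{L^2}\ls\norm\phi_{H^{-1/4}},\qquad\norm{\LL\phi}_{H^r}\ls\norm\phi_{H^{r-1/2}}\quad(\tfrac12\le r\le\tfrac32).
\end{equation}

The next lemma changes the value of a field on $\Gamma$ at a cost $\rho(h)$.

\begin{lem}\label{corrector}
For $p\in\oH^{1/2+s}(\Sigma)$, $q\in H^s(\Gamma)$ and $0<h\le1$, there is $\psi\in\oH^2(\Sigma)$ such that
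\[
\norm{(\LL(\psi-p),\,h\psi,\,\psi|_\Gamma+q)}_{X,h}\ls\rho(h)\big(\norm p_{H^{1/2+s}}+\norm q_{H^s}\big).
\]
\end{lem}

\begin{proof}
Normalize the data to have size $1$. If $h$ is bounded below we take $\psi=0$, so let $h$ be small. Put $g=-q-(S_hp)|_\Gamma$, so that $\norm g_{H^s}\ls1$. Let $\phi_\epsilon=\chi(y_1/\epsilon)g_\epsilon(\theta)$, where $g_\epsilon$ is a mollification of $g$ at scale $\epsilon$; if $d=2$ then $g_\epsilon=g$. We have
\[
\norm{\phi_\epsilon}_{H^r}\ls\epsilon^{1/2-r}\qquad(-\tfrac14\le r\le2).
\]
For negative $r$ this follows from Hardy's inequality $\norm f_{L^2(y_1<\epsilon)}\ls\epsilon^{-r}\norm f_{H^{-r}}$.

Let $\phi$ be the average of the $\phi_\epsilon$ over the dyadic $\epsilon\in[h,h^{2/3}]$. There are $I\asymp\rho(h)^{-2}$ such scales. Summing geometric series gives
\[
\norm\phi_{H^{-1/4}}\ls h^{1/2}/I,\qquad\norm\phi_{H^r}\ls h^{1/2-r}/I\quad(\tfrac12<r\le2).
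\]
For $\epsilon'\le\epsilon$, the $H^{1/2}$ inner product of $\phi_\epsilon$ and $\phi_{\epsilon'}$ is $\ls\norm{\phi_\epsilon}_{H^1}\norm{\phi_{\epsilon'}}_{L^2}\ls(\epsilon'/\epsilon)^{1/2}$. Hence $\norm\phi_{H^{1/2}}\ls I^{-1/2}$. Also $\norm{\phi|_\Gamma-g}_{0,h}\ls h^{2s/3}$.

Let $\psi$ be $S_hp+\phi$ minus its mean. That mean is $O(h^{1/2}\rho(h))$. The terms $\LL(S_hp-p)$ and $hS_hp$ contribute $O(h^s)$ to the norm in question. The remaining terms contribute $O(\rho(h))$, by \eqref{lift} and the bounds on $\phi$.
\end{proof}

\subsection{The Stokes problem with slip on the whole boundary}

By Korn's inequality $a$ is coercive on $H^1(\Omega)$, because a rigid motion that vanishes on $\Sigma_w$ is zero. The form $a$ is also bounded on $H^{1+\vartheta}\times H^{1-\vartheta}$ for $|\vartheta|<1/2$. We use two published results.
\begin{enumerate}
\item[(a)] \v Sne\u\i berg's theorem \cite{Sn}: a bounded operator between two complex interpolation scales that is invertible at an interior parameter is invertible at all nearby parameters.
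\item[(b)] Gaffney's inequality \cite{MTV}: on a bounded Lipschitz domain with a uniform exterior ball condition, an $L^2$ field with divergence and curl in $L^2$ and zero normal trace lies in $H^1$, with the corresponding estimate.
\end{enumerate}
Since $\omega<\pi$, (b) applies to $\Omega$. It shows that the Helmholtz projection $\mathbb H$ maps $H^1(\Omega)$ boundedly onto $V_0$.

\begin{lem}\label{slip}
There is $s_0>0$ such that the following holds for $0<s\le s_0$. If $v\in V_0$ and $|a(v,w)|\le\norm w_{H^{1-s}}$ for all $w\in V_0$, then $\norm v_{H^{1+s}}\ls1$.
\end{lem}

\begin{proof}
For $1/2<r<3/2$ let $W^r=\{w\in H^r(\Omega):w\cdot\nu=0\text{ on }\p\Omega\}$. By transversality there are Lipschitz fields $\xi_1,\xi_2$ on $\p\Omega$ such that $\xi_i\cdot\nu=\delta_{ij}$ on the $j$th face. Given $w$, extend its normal trace from the $i$th face to a function $g_i$ on $\p\Omega$, and subtract from $w$ an extension of $g_1\xi_1+g_2\xi_2$ to $\Omega$. This defines a bounded projection $H^r\to W^r$ that does not depend on $r$. Hence the $W^r$ form a complex interpolation scale.

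The map
\[
(v,\pi)\mapsto\big(a(v,\cdot)-(\pi,\dv\,\cdot),\ \dv v\big),\qquad W^{1+\vartheta}\times\oH^\vartheta\to(W^{1-\vartheta})^*\times\oH^\vartheta,
\]
is bounded for $|\vartheta|<1/2$. It is invertible for $\vartheta=0$, since $a$ is coercive and $\dv:H^1_0\to\oH^0$ is onto. By (a) it is invertible for $|\vartheta|\le s_0$.

Extend the functional $a(v,\cdot)$ from $V_0$ to $W^{1-s}$ by Hahn--Banach, and apply the inverse. We obtain $v'\in V_0$ with $\norm{v'}_{H^{1+s}}\ls1$ and $a(v'-v,\cdot)=0$ on $V_0$. Thus $v'=v$.
\end{proof}

\section{Elliptic theory for the resolvent problem}\label{resolvent}

For $\lambda\in\mathbb C$ put $h=\min\{1,1/|\lambda|\}$ and $\B_\lambda(U,w)=\lambda(v,w)+\mathfrak b(U,w)$. We seek $U\in V\times\oH^1(\Sigma)\times L^2(\Gamma)$ such that
\begin{equation}\label{res}
\begin{cases}
\lambda\eta=v_\nu+p,\qquad z=\lambda\eta|_\Gamma+q,\\
\B_\lambda(U,w)=\lambda(F^0,w)+F[w]+\br{f,w}\quad\text{for all }w\in V_1.
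\end{cases}
\end{equation}
The data $(f,p,q)$ will carry the initial values. We measure them in $\mathcal D=H^{-1+s}(\Omega)\times\oH^{1/2+s}(\Sigma)\times H^s(\Gamma)$. By \eqref{Q}, the functional $\B_\lambda(U,\cdot)$ itself has the form $\lambda(F^0,\cdot)+F[\cdot]$ with
\begin{equation}\label{asdata}
\norm F_{Y,h}\ls\norm U_{X,h}.
\end{equation}

\begin{prop}\label{resprop}
The eigenvalues are isolated, and the nonzero ones satisfy $\re\lambda\le-\gamma_*<0$. Zero is an eigenvalue exactly when $\ker Q\ne\{0\}$. There are $R_0,\vartheta_0>0$ such that the set $\mathcal O_\infty=\{|\lambda|\ge R_0,\ |\arg\lambda|\le\pi/2+\vartheta_0\}$ contains no eigenvalue. Away from the eigenvalues, \eqref{res} has a unique solution, which depends meromorphically on $\lambda$. Moreover
\begin{equation}\label{resest}
\norm U^\sharp_{X,h}\ls\norm F^\sharp_{Y,h}+\rho(h)\norm{(f,p,q)}^\sharp_{\mathcal D},
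\end{equation}
uniformly on $\mathcal O_\infty$ and on each compact set free of eigenvalues.
\end{prop}

\begin{proof}
In Steps 1--4 we take $(f,p,q)=0$ and write $\NN=\norm F_{Y,h}$.

\emph{Step 1 - Energy estimate for large $\lambda$.} Let $|\lambda|\ge1$, so that $v\in V_1$ and $\eta=v_\nu/\lambda$. Put
\begin{gather*}
\norm w_*^2=h^{-1}\norm w_{L^2}^2+\norm w_{H^1}^2+\norm{w_\nu}_{L^2(\Gamma)}^2+h\norm{w_\nu}_{H^1}^2,\\
b_\lambda(v,w)=\lambda(v,w)+a(v,w)+(\kappa v_\nu,w_\nu)_\Gamma+\lambda^{-1}\sigma(\nabla v_\nu,\nabla w_\nu)_\Sigma.
\end{gather*}
Let $\NN_0=\sup_w|b_\lambda(v,w)|/\norm w_*$. We claim that $\norm v_*\ls\NN_0$ when $\re\lambda\ge0$. Write
\[
A=h^{-1}\norm v_{L^2}^2,\qquad B=h\sigma\norm{\nabla v_\nu}_{L^2}^2,\qquad D=a(v,\bar v)+(\kappa v_\nu,\bar v_\nu)_\Gamma,
\]
so that $\norm v_*^2\asymp A+B+D$. Test with $w=\bar v$. The real part gives $D\le\NN_0\norm v_*$, and then the modulus gives $A\le B+2\NN_0\norm v_*$.

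Fix $K\ge1$ and let $\phi$ be the spectral projection of $v_\nu$ onto $\{\Lambda>K/h\}$. Put $B'=h\sigma\norm{\nabla\phi}_{L^2}^2$. By the trace theorem, $B-B'\ls K\norm{v_\nu}_{H^{1/2}}^2\ls KD$. Since $\norm\phi_{L^2}\le(h/K)\norm{\nabla\phi}_{L^2}$, the field $w=\LL\bar\phi$ satisfies
\[
h^{-1}\norm w_{L^2}^2\ls K^{-2}B',\qquad\norm w_{H^1}^2+\norm\phi_{L^2(\Gamma)}^2\ls\norm\phi_{L^2}\norm\phi_{H^1}\ls B'.
\]
For this $w$, the last term of $b_\lambda(v,w)$ has modulus $B'$. Therefore $B'\ls\NN_0^2+K^{-2}A+D$, with a constant independent of $K$. Fixing $K$ large gives $A+B+D\ls\NN_0^2+\NN_0\norm v_*$, which proves the claim.

Rotating $\lambda$ by an angle $\vartheta$ changes $b_\lambda(v,w)$ by $O(\vartheta)\norm v_*\norm w_*$. Also $\B_\lambda(U,w)-b_\lambda(v,w)=O(h)\norm v_*\norm w_*$, and the right side of \eqref{res} is $O(\NN\norm w_*)$. So on a suitable $\mathcal O_\infty$,
\begin{equation}\label{en}
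h^{-1/2}\norm v_{L^2}+\norm v_{H^1}+h^{-1/2}\norm\eta_{H^1}+\norm z_{L^2(\Gamma)}\ls\NN .
\end{equation}

\emph{Step 2 - Solvability.} For any $\lambda$, write $v=v^0+\lambda\LL\eta$ and $w=w^0+\LL\phi$ with $v^0,w^0\in V_0$. Then $\B_\lambda$ is a form on $V_0\times\oH^1$ that is polynomial in $\lambda$. It differs from the coercive form $a(v^0,w^0)+\sigma(\nabla\eta,\nabla\phi)_\Sigma$ by a compact one, since $\LL:\oH^1\to H^1(\Omega)$ is compact by \eqref{lift}. It is therefore Fredholm of index zero, and it is invertible on $\mathcal O_\infty$ by \eqref{en}. By the analytic Fredholm theorem the inverse is meromorphic, with poles at the eigenvalues. In particular \eqref{en} also holds on compact sets free of eigenvalues.

For an eigenfunction, the choice $w=\bar v$ gives
\[
\re\lambda\,\big(\norm v_{L^2}^2+Q(\eta,\bar\eta)\big)+D=0.
\]
If $\re\lambda\ge0$, it follows that $v=0$, $\lambda\eta=0$ and $\eta\in\ker Q$. Each half-plane $\{\re\lambda\ge-\gamma\}$ contains only finitely many eigenvalues, so $\gamma_*>0$.

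\emph{Step 3 - Regularity of $v$.} Since $v_\nu=\lambda\eta$, interpolation and \eqref{en} give
\[
h^s\norm{v_\nu}_{H^{1/2+s}}\ls\norm{v_\nu}_{H^{1/2}}+h^{1/2}\norm{v_\nu}_{H^1}\ls\NN.
\]
This also bounds $|z|_h$. For $w\in H^1(\Omega)$ let $\mathfrak l(w)=\lambda(F^0-v,\mathbb Hw)$. By \eqref{en}, $|\mathfrak l(w)|\ls h^{-1/2}\NN\norm w_{L^2}$. By the equation, $\mathfrak l(w)=a(v,\mathbb Hw)-\br{F^1,\mathbb Hw}$, so $|\mathfrak l(w)|\ls\NN\norm w_{H^1}$. Interpolating, $|\mathfrak l(w)|\ls h^{-s/2}\NN\norm w_{H^{1-s}}$.

For $w\in V_0$ we now have
\[
|a(v-\LL v_\nu,w)|=|\mathfrak l(w)+\br{F^1,w}-a(\LL v_\nu,w)|\ls h^{-s}\NN\norm w_{H^{1-s}}.
\]
Lemma \ref{slip} and \eqref{lift} give $h^s\norm v_{H^{1+s}}\ls\NN$.

\emph{Step 4 - Regularity of $\eta$.} Taking $w=\LL\phi$ gives $\sigma(\nabla\eta,\nabla\phi)_\Sigma=\mathfrak l_1(\phi)+\mathfrak l_2(\phi)$, where $\mathfrak l_2(\phi)=\lambda(F^0-v,\LL\phi)$ and $\mathfrak l_1$ collects the other terms. We have $|\mathfrak l_2(\phi)|\ls h^{-1/2}\NN\norm\phi_{L^2}$. Integrating the $F^2$ term by parts and using Step 3, we get
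\[
|\mathfrak l_1(\phi)|\ls h^{-s}\NN\big(\norm\phi_{H^{1/2-s}(\Sigma)}+\norm\phi_{H^{-s}(\Gamma)}\big).
\]
Regularity for the Neumann problem on the smooth manifold $\Sigma$ \cite{LM} gives $\eta=\eta_1+\eta_2$, with $\norm{\eta_1}_{H^{3/2+s}}\ls h^{-s}\NN$ and $\norm{\eta_2}_{H^2}\ls h^{-1/2}\NN$. Writing $\eta=S_h\eta+(1-S_h)\eta_1+(1-S_h)\eta_2$, we find
\[
\norm\eta_{H^{3/2+s}}\ls h^{-1/2-s}\norm\eta_{H^1}+\norm{\eta_1}_{H^{3/2+s}}+h^{1/2-s}\norm{\eta_2}_{H^2}\ls h^{-s}\NN.
\]
Interpolation with \eqref{en} bounds $\norm\eta_{H^{3/2}}$. Thus $\norm U_{X,h}\ls\NN$.

\emph{Step 5 - The data $(f,p,q)$.} For bounded $\lambda$, the triple $U'=(-\LL p,0,q)$ satisfies the first line of \eqref{res}. For large $\lambda$, the same is true of $U'=(\LL(\psi-p),\psi/\lambda,\psi|_\Gamma+q)$, with $\psi$ from Lemma \ref{corrector}. In both cases $\norm{U'}_{X,h}\ls\rho(h)\norm{(0,p,q)}_{\mathcal D}$. By \eqref{asdata}, subtracting $U'$ reduces the problem to $p=q=0$.

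For bounded $\lambda$, we include $f$ in $F^1$. For large $\lambda$, we write
\[
\br{f,w}=\br{f,(1-S_{\sqrt h})w}+\lambda\br{\lambda^{-1}f,S_{\sqrt h}w}.
\]
These are terms of type $F^1$ and $F^0$, with $Y,h$ norm $\ls h^{s/2}\norm f_{H^{-1+s}}$. This proves \eqref{resest} without the $\sharp$.

\emph{Step 6 - Tangential regularity.} Let $R_\tau$ act on $v$ by the Piola transform of the flow. Let it act on $\eta,z,p,q$ by $T_\tau$ followed by multiplication by the Jacobian of the flow on $\Sigma$. Then $R_\tau$ preserves $V$, $V_1$, mean values, and the first line of \eqref{res}. It differs from $T_\tau$ by a smooth factor $I+O(\tau)$.

After a change of variables, $\B_\lambda(R_\tau U,w)-\B_\lambda(U,R_{-\tau}w)$ is a form of the same differential type as $\B_\lambda$, with coefficients $O(\tau)$. As in \eqref{asdata}, it is a forcing term of norm $\ls|\tau|\norm U_{X,h}$. Likewise, evaluating the right side of \eqref{res} at $R_{-\tau}w$ replaces $(F,f)$ by $(T_\tau F,T_\tau f)$, up to errors of relative size $O(\tau)$ in the same norms. So $R_\tau U-U$ solves \eqref{res}, and Step 5 bounds it by $|\tau|^k$ times the right side of \eqref{resest}. This proves \eqref{resest}.

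Finally, \eqref{resest} and Cauchy's formula show that the solution operator is meromorphic in these stronger norms too.
\end{proof}

\section{The linear evolution}\label{evolution}

We now solve \eqref{kin} and \eqref{lin} with $F$ given.

\begin{thm}\label{linthm}
Let $v_0\in V$, $\int_\Sigma\eta_0=0$ and $F\in\Y_\gamma$. Put $\NN=\norm{v_0}^\sharp_{H^{1+s}}+\norm{\eta_0}^\sharp_{H^{3/2+s}}+\tn F_\gamma$, and assume it is finite.
\begin{enumerate}
\item Suppose that $\gamma<0$, or that $Q>0$ and $\gamma<\gamma_*$. Then there is a unique solution $U=\mathcal S(v_0,\eta_0,F)\in\X_\gamma$, and $\tn U_\gamma\ls\NN$. Uniqueness and the estimate also hold on each interval $[0,T)$.
\item If $0<\gamma<\gamma_*$, then $U=(0,c,0)+U'$ with $c\in\K=\ker Q$ and $|c|+\tn{U'}_\gamma\ls\NN$.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1 - Existence.} Let $\mathsf m$ be the outer conormal of $\Sigma$ along $\Gamma$, and define $z_0\in H^s(\Gamma)$ by
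\[
\kappa z_0=F^3(0)+(F^2(0)-\sigma\nabla\eta_0)\cdot\mathsf m-Q_\Gamma\eta_0.
\]
Set $U_0=(v_0,\eta_0,z_0)$ and $\gamma_1=|\gamma|+1$. Write $U=e^{-\gamma_1t}U_0+\tilde U$ and $F=e^{-\gamma_1t}F(0)+\tilde F$. Put
\[
\br{f,w}=\gamma_1(v_0-F^0(0),w)+F(0)[w]-\mathfrak b(U_0,w),\qquad p=(v_0)_\nu+\gamma_1\eta_0,\qquad q=-\gamma_1\eta_0|_\Gamma-z_0.
\]
After integration by parts on $\Sigma$, the integrals over $\Gamma$ in $\br{f,w}$ cancel, by the choice of $z_0$. Hence $\norm{(f,p,q)}^\sharp_{\mathcal D}\ls\NN$.

The Laplace transform of $\tilde U$ must solve \eqref{res} with data $\widehat{\tilde F}$ and $(\lambda+\gamma_1)^{-1}(f,p,q)$. That is, it equals $m(\lambda)\widehat{\tilde F}+\mathsf g(\lambda)$, where by \eqref{resest}
\[
\norm{m(\lambda)F}^\sharp_{X,h}\ls\norm F^\sharp_{Y,h},\qquad\norm{\mathsf g(\lambda)}^\sharp_{X,h}\ls h\rho(h)\NN.
\]
In case (1), these bounds hold on a sector $\{|\arg(\lambda+\gamma')|\le\pi/2+\vartheta\}$ with $\gamma<\gamma'<\gamma_1$ and $\vartheta$ small. Lemma \ref{mult} then produces $\tilde U$ and its estimate. The equations hold by the uniqueness of Laplace transforms.

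The estimate in Lemma \ref{mult} is causal. To apply it on $[0,T)$, freeze $F$ after any time $T'<T$.

\emph{Step 2 - Uniqueness.} Suppose the data vanish. Then $\Xi=\int_0^tv$ lies in $V_1$, since $\Xi_\nu=\eta$. Integrate \eqref{lin} in time and take $w=\Xi(t)$. With $\psi=\int_0^t\eta$ we get
\[
\frac12\frac d{dt}\big(\norm\Xi_{L^2}^2+Q(\psi,\psi)\big)+a(\Xi,\Xi)+(\kappa\eta,\eta)_\Gamma=0.
\]
Hence $\Xi=0$.

\emph{Step 3 - The kernel.} In case (2), the only possible singularity in the sector is at $\lambda=0$. Suppose a solution of \eqref{res} has the expansion $\lambda^{-j}U_1+\lambda^{1-j}U_2+\cdots$ with $j\ge1$ and $U_1\ne0$. Then $U_1$ is an eigenfunction, so $U_1=(0,\eta_1,0)$ with $\eta_1\in\K$. If $j\ge2$, then $(v_2)_\nu=\eta_1$, $z_2=\eta_1|_\Gamma$ and $\mathfrak b(U_2,\cdot)=0$. Testing with $\bar v_2$ gives $v_2=0$, so $\eta_1=0$, a contradiction. The pole is therefore simple.

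We may thus write $m=\Pi/\lambda+m_0$ and $\mathsf g=c_1/(\lambda(\lambda+\gamma_1))+\mathsf g_0$. Here $\Pi$ and $c_1$ take values in $\K$, a finite-dimensional space of smooth functions. By \eqref{mod}, $m_0$ and $\mathsf g_0$ obey the bounds of Step 1 on the whole sector. The polar parts contribute $\Pi\int_0^t\tilde F+c_1(1-e^{-\gamma_1t})/\gamma_1$. This differs from its limit as $t\to\infty$ by an element of $\X_\gamma$ of norm $\ls\NN$.
\end{proof}

\section{Nonlinear estimates}\label{nonlinear}

Let $\mathcal A(\Omega)$, $\mathcal A(\Sigma)$ and $\mathcal A(\Gamma)$ be the classes defined by \eqref{timenorm} with the families $|\cdot|_h^\sharp$. For $r\in\{0,-1\}$, let $\mathcal H^r$ be the class defined with the family $\norm\cdot^\sharp_{r,h}$ on $\Omega$.

\begin{lem}\label{algebra}
The estimate $\tn{fg}_{\gamma+\gamma'}\ls\tn f_\gamma\tn g_{\gamma'}$ holds for the products
\[
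\mathcal A\cdot\mathcal A\subset\mathcal A,\qquad\mathcal A(\Omega)\cdot\mathcal H^0\subset\mathcal H^0,\qquad\mathcal H^0\cdot\mathcal H^0\subset\mathcal H^{-1}.
\]
If $f\in\mathcal A$, then $f(t)$ is continuous and $\norm{f(t)}_{L^\infty}\ls e^{-\gamma t}\tn f_\gamma$. If in addition $\tn f_0$ is small, $\F$ is smooth and $\F(x,0)=0$, then $\tn{\F(x,f)}_\gamma\ls\tn f_\gamma$. On $\Gamma$ with $d=2$, it suffices that $\F\in C^1$.
\end{lem}

\begin{proof}
We use the quantity $\br\cdot^\sharp_{r,t}$ defined in \eqref{bracket}. The splitting $g(t')=g(0)+(g(t')-g(0))$ shows that
\[
\br{g(t')}^\sharp_{r,\ut}\ls e^{-\gamma't}\tn g_{\gamma'}\qquad\text{for }t-\ut/2\le t'\le t,
\]
and also for $t'=0$ if $t\le1$. Now write
\[
(fg)(t)-(fg)(t')=(f(t)-f(t'))\,g(t)+f(t')\,(g(t)-g(t')),
\]
with $t'=0$ or $t'=t-h$. Apply Lemma \ref{prod}, placing each difference in the norm at scale $t$ or $h$ respectively. For the part $h^{-1/2}\norm\cdot_{L^2}$ of the norm, use that lemma with $r_1=0$ and scale $0$. The first and third terms in \eqref{timenorm} are covered by the lemma at scale $1$. The $L^\infty$ bound is also part of Lemma \ref{prod}.

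For the composition, write
\[
\F(x,f(t))-\F(x,f(t'))=\int_0^1\p_f\F\big(x,f(t')+\vartheta(f(t)-f(t'))\big)\,d\vartheta\;(f(t)-f(t')),
\]
and similarly for $\F(x,f(t))-\F(x,0)$. Then use Lemma \ref{comp}. If $\Gamma$ is finite, only a bound on $\p_f\F$ is needed.
\end{proof}

\begin{prop}\label{nl}
If $\tn U_0$ and $\tn{U'}_0$ are small, then for each $\gamma\in\R$, on any interval $[0,T)$,
\begin{equation}\label{lip}
\tn{N(U)-N(U')}_\gamma\ls\big(\tn U_0+\tn{U'}_0\big)\tn{U-U'}_\gamma .
\end{equation}
Suppose moreover that $\sw\in C^\infty$ and $\gamma\ge0$. Then $N:\X_\gamma\to\Y_\gamma$ is smooth near $0$. The operator $DN(U):\X_\gamma\to\Y_\gamma$ is a Lipschitz function of small $U\in\X_0$, and $DN(0)=0$.
\end{prop}

\begin{proof}
By the bounds on $\PP$ and the trace theorem, the following are bounded linear functions of $U\in\X_\gamma$:
\begin{gather*}
\mathfrak f=(v,\PP\eta,\nabla\PP\eta)\in\mathcal A(\Omega),\qquad\mathfrak g=(\mathfrak f,\nabla\mathfrak f,\PP v_\nu,\nabla\PP v_\nu)\in\mathcal H^0,\\
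(\eta,\nabla\eta)\in\mathcal A(\Sigma),\qquad(\eta,\nabla_\Gamma\eta,z)|_\Gamma\in\mathcal A(\Gamma).
\end{gather*}
Let $c$ denote any smooth function of $(x,\mathfrak f)$. The matrix $M$ is of this form and equals $I$ when $\mathfrak f=0$. Schematically, therefore,
\[
\nabla_\Phi\mathbf v=\nabla v+c\,\mathfrak f\mathfrak g,\qquad\nabla_\Phi\mathbf w=\nabla w+c\,\mathfrak f\,\nabla w+c\,\mathfrak g\,w,\qquad(\dt\Phi,\nabla\dt\Phi)=c\,\mathfrak g.
\]
It follows from \eqref{pulled} that $N^0=c\,\mathfrak f\mathfrak f$, and that $\br{N^1,w}$ is a finite sum of terms
\[
\int_\Omega c\,\mathfrak f\mathfrak g\,\nabla w,\qquad\int_\Omega c\,\mathfrak g\mathfrak g\,w,\qquad\int_{\Sigma_w}c\,\mathfrak f\mathfrak f\,w,\qquad\int_\Sigma\mathcal R(y,\eta,\nabla\eta)\,w_\nu.
\]
Here $\mathcal R$ is the remainder in the first order Taylor expansion of $-\p_\eta L$. Similarly, $N^2$ is the Taylor remainder of $-\p_{\nabla\eta}L$, and $N^3$ is that of $-\p_\eta l-W$.

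By Lemma \ref{algebra},
\[
c\,\mathfrak f\mathfrak f\in\mathcal A(\Omega),\quad c\,\mathfrak f\mathfrak g\in\mathcal H^0,\quad c\,\mathfrak g\mathfrak g\in\mathcal H^{-1},\quad\mathcal R,N^2\in\mathcal A(\Sigma),\quad N^3\in\mathcal A(\Gamma).
\]
The first integral defines an element of $\mathcal H^{-1}$ because $\nabla:H^{1-s}\to H^{-s}$ is bounded. The last two do so because $H^{1-s}(\Omega)$ has traces in $L^2(\p\Omega)$. Thus $N(U)\in\Y_\gamma$.

Every term is at least quadratic. To prove \eqref{lip}, write each difference as the average of a derivative times $U-U'$. Then use Lemma \ref{algebra} with weight $\gamma$ on $U-U'$ and weight $0$ on the other factors. For $d=2$ this needs only $\p W\in C^1$. The remaining assertions follow in the same way from Taylor's formula.
\end{proof}

\section{Global existence and decay}\label{global}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1 - Existence and uniqueness.} By \eqref{data}, Theorem \ref{linthm}(1) and \eqref{lip}, the map $U\mapsto\mathcal S(v_0,\eta_0,N(U))$ is a contraction on a small ball of $\X_\gamma$. Its fixed point is a solution. It satisfies $\tn U_\gamma\ls\mathcal I$ and is Lipschitz in the data. The bound \eqref{decay} follows from \eqref{timenorm} and Lemma \ref{algebra}.

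Two solutions as in item (2) satisfy $\tn{U-U'}_{-1}\ls\delta_0\tn{U-U'}_{-1}$ on $[0,T)$. They coincide if $\delta_0$ is small.

\emph{Step 2 - The contact law.} Let $g$ be smooth on $\Gamma$, and let $\phi_\epsilon$ be $\chi(y_1/\epsilon)g(\theta)$ minus its mean. Test \eqref{pulled} with $w=\LL\phi_\epsilon$ and integrate against a test function of time. Since $\norm w_{H^{1-s}}\ls\epsilon^s$, the integrals over $\Omega$ and $\Sigma_w$ tend to zero, as does the term involving $\p_\eta L$. Since $\nabla\eta$ is continuous, the limit gives
\[
\p_{\nabla\eta}L\cdot\mathsf m+\p_\eta l+W=0\quad\text{on }\Gamma .
\]
The first two terms form the boundary part of the first variation of $E$. So the left side is a positive multiple of $\sigma\cos\omega-\sigma_w+\sw(\mathsf v)$, and the contact law holds. It holds pointwise because all of its terms are continuous for $t>0$.

\emph{Step 3 - Time regularity.} For $\vartheta$ near $1$, the triple
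\[
U_\vartheta(t)=(\vartheta v(\vartheta t),\ \eta(\vartheta t),\ \vartheta z(\vartheta t))
\]
solves the system with data $(\vartheta v_0,\eta_0)$ and parameters $\vartheta\mu$, $\vartheta\beta$, $\vartheta^2E$ and $\vartheta^2\sw(\cdot/\vartheta)$. Treat the change of parameters as part of the forcing. The fixed point equation is then smooth in $(\vartheta,U)$, and Step 1 still applies to it. By the implicit function theorem and uniqueness, $U_\vartheta\in\X_\gamma$ depends smoothly on $\vartheta$ and on the data. It vanishes for zero data, so its $\vartheta$-derivatives at $\vartheta=1$ are $O(\mathcal I)$. These derivatives control $t^j\dt^jU$.

\emph{Step 4 - Optimality of the rate.} Suppose \eqref{decay} holds for some $\gamma>\gamma_*$. Let $v_0\in V$ be smooth. By \eqref{lip}, the solution with data $(\epsilon v_0,0)$, divided by $\epsilon$, converges as $\epsilon\to0$ to the linear solution $\mathcal S(v_0,0,0)$. This limit therefore decays in $H^1\times H^1$ at rate $\gamma$. Its Laplace transform extends holomorphically to $\{\re\lambda>-\gamma\}$, where it solves \eqref{res} with right side $(v_0,w)$ and $p=q=0$.

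That half-plane contains an eigenvalue $\lambda_*\ne0$, with eigenfield $v_*\in V_1\setminus\{0\}$. As a form in $(v,w)\in V_1\times V_1$, $\B_{\lambda_*}$ is symmetric. Taking $w=v_*$ thus gives $(v_0,v_*)=0$. But smooth elements of $V$ are $L^2$-dense in $V_1=V_0\oplus\LL\oH^1$: use compactly supported solenoidal fields and lifts of eigenfunctions of $\Lambda$. So $v_*=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{family}]
Identify $c$ and $\mathfrak e(c)$ with the constant triples $(0,c,0)$ and $(0,\mathfrak e(c),0)$. By Theorem \ref{linthm}(2), the formula
\[
c+U'\mapsto\mathcal S\big(v_0,\ \eta_0+c-\mathfrak e(c),\ N(\mathfrak e(c)+U')-N(\mathfrak e(c))\big)
\]
defines a map on a small ball of $\K\oplus\X_\gamma$. The forcing equals $\int_0^1DN(\mathfrak e(c)+\vartheta U')U'\,d\vartheta$. By Proposition \ref{nl}, its Lipschitz constant on the ball is comparable to the radius. The same is true of $c-\mathfrak e(c)$. Hence there is a fixed point, of norm $\ls\mathcal I$.

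Now $c$ is a stationary solution of the homogeneous linear problem, and $\mathfrak e(c)$ is a stationary solution of the nonlinear problem. It follows that $U=\mathfrak e(c)+U'$ solves \eqref{kin} and \eqref{lin} with data $(v_0,\eta_0)$. The uniqueness argument above used only the weight $\gamma=-1$, so it applies here too.
\end{proof}

\section{Breakdown below the threshold}\label{breakdown}

The contact law bounds the speed of the contact line. We show that over a time $T$ it can hold back only fluid whose speed is $O(\log(1/T))$.

\begin{proof}[Proof of Theorem \ref{break}]
\emph{Step 1 - The data.} Near a point of $\Gamma$, choose the coordinates so that $dx=dy_1\,d\theta\,d\zeta$. Let $\chi_0\in C_c^\infty(\R^d)$ equal $1$ on $[-1,1]^d$. For small $R>0$ put
\[
A=\log^2(1/R),\qquad T=R^{20},\qquad\psi=Ay_1\chi_0\big((y_1,\theta,\zeta)/R\big),\qquad\varphi=\p_{y_1}\psi\,\p_\zeta-\p_\zeta\psi\,\p_{y_1}.
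\]
The field $\varphi$ is solenoidal and tangent to the wall, and it equals $A\p_\zeta$ on $[-R,R]^d$. Let $u_0=\varphi|_\Omega$. Then $\norm{u_0}_{H^r}\ls AR^{d/2-r}\to0$ as $R\to0$, and $\norm\varphi_{C^2}\ls R^{-3}$.

Suppose a weak solution satisfies \eqref{energy} and $\norm\eta_{C^1}\le\delta_1$ on $[0,T]$. If $\delta_1$ is small, the Korn and trace inequalities on $\Omega(t)$ hold uniformly. Also
\[
E(t)-E(0)=\tfrac12Q(\eta,\eta)+O(\delta_1)\norm\eta_{H^1}^2\ge0,
\]
and so $\norm u_{L^2}\ls1$.

\emph{Step 2 - Relative energy.} Let $w=u-\varphi$. Combine \eqref{energy}, \eqref{weak}, and the transport identity $\frac d{dt}\int_{\Omega(t)}\frac12|\varphi|^2=\int_{\Omega(t)}\varphi\cdot(u\cdot\nabla\varphi)$. This gives
\[
\tfrac12\norm{w(t)}_{L^2}^2+\int_0^ta_\tau(w,w)\le\int_0^t\Big(\delta E[\varphi]+\int_{\Gamma(\tau)}\sw(\mathsf v)\varphi\cdot\mathsf n-a_\tau(\varphi,w)-\int_{\Omega(\tau)}w\cdot(u\cdot\nabla\varphi)\Big)d\tau.
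\]
The contact law gives $|\sw(\mathsf v)|\le2\sigma$, so the first two terms are $O(AR^{d-2})$. After an integration by parts in $a_\tau(\varphi,w)$, the last two are $O(R^{-3}\norm w_{L^2}^{1/2}\norm w_{H^1}^{1/2})$. By Young's inequality,
\[
\norm{w(t)}_{L^2}^2+\int_0^t\norm w_{H^1}^2\ls\int_0^t\big(AR^{d-2}+R^{-4}\norm w_{L^2}^{2/3}\big).
\]
This first gives $\norm w_{L^2}^2\ls R^{-4}T=R^{16}$. Reinserting that bound, we obtain
\begin{equation}\label{rel}
\int_0^T\norm w_{H^1}^2\ls AR^{d-2}T.
\end{equation}

\emph{Step 3 - The contradiction.} By the contact law, $|\dt\eta|\ls1$ on $\Gamma$. Since $\norm\eta_{C^1}\le\delta_1$, it follows that $|\eta|\ls T\ll R$ on the strip $\Pi=\{0<y_1<T,\ |\theta|<R\}$ for $t\le T$. There the kinematic condition reads $\dt\eta=A+O(|w|)$, where $w$ is evaluated on the free surface.

In one dimension $\norm f_{L^p}\ls\sqrt p\,\norm f_{H^{1/2}}$ for $p\ge2$. Use this in $y_1$ with $p=\log(1/T)$, together with Cauchy--Schwarz in $\theta$ and the trace theorem. We get
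\[
\frac1{|\Pi|}\int_\Pi|w|\ls\big(R^{2-d}\log(1/T)\big)^{1/2}\norm w_{H^1}.
\]
Now average the kinematic condition over $\Pi$, integrate over $[0,T]$, and use \eqref{rel}. The result is
\[
AT\ls T+T\big(A\log(1/T)\big)^{1/2}.
\]
Hence $A\ls\log(1/R)$, which is false for small $R$.
\end{proof}

\appendix
\section{Analysis tools}

\subsection{Product estimates}

On $\Omega$, $\Sigma$ or $\Gamma$, and for $0<t\le1$, define
\begin{equation}\label{bracket}
\br g_{r,t}=\inf\big\{\norm{g_1}_{r,1}+\rho(t)^{-1}\norm{g_2}_{r,t}:g=g_1+g_2\big\}.
\end{equation}
Define $\br g^\sharp_{r,t}$ in the same way from the $\sharp$ norms.

\begin{lem}\label{prod}
Let $r_1,r_2\in\{0,n/2\}$ and $r=r_1+r_2-n/2$, where on $\Sigma$ we exclude $r_1=r_2=0$. For $0\le h\le t\le1$,
\[
\norm{fg}_{r,h}\ls\min\big\{\norm f_{r_1,h}\br g^\sharp_{r_2,t},\ \norm f^\sharp_{r_1,h}\br g_{r_2,t}\big\},\qquad\norm{fg}^\sharp_{r,h}\ls\norm f^\sharp_{r_1,h}\br g^\sharp_{r_2,t}.
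\]
If $\br g^\sharp_{n/2,t}$ is finite, then $g$ is continuous and $\norm g_{L^\infty}\ls\br g^\sharp_{n/2,t}$.
\end{lem}

\begin{proof}
It suffices to prove the bounds with $\rho(t)^{-1}\norm g_{r_2,t}$ in place of $\br g_{r_2,t}$, since the case $t=1$ then handles $g_1$. Localize and, if $d=3$, straighten a nonvanishing $Z_j$ to $\p_3$. Then extend in the remaining $n$ variables, using extension by zero when $r=-1$. This reduces the problem to $\R^n\times\R^{d-2}$, with frequencies $\xi=(\xi',\xi_3)$.

Put $m_h(\xi)=(1+h|\xi|)^s$ and $\xi^0=\xi^1+\xi^2$. We must bound a trilinear form with kernel
\[
\frac{\br{\xi^0}^rm_h(\xi^0)}{\br{\xi^1}^{r_1}m_h(\xi^1)\,\br{\xi^2}^{r_2}m_t(\xi^2)}.
\]
We claim that this kernel is $\ls\varpi(\xi^i)$, where $\varpi(\xi)=\br\xi^{-n/2}m_t(\xi)^{-1}$ and $\xi^i$ is the smallest of the three frequencies. The other two frequencies have comparable size. For $i=2$ the claim follows from $r_2\le n/2$. For $i=1$ it follows from $r_1\le n/2$ and the fact that $m_h/m_t$ is nonincreasing. For $i=0$ it follows from $r_1+r_2\ge0$.

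Now $\varpi(\xi)\le\varpi(\xi')$ and $\norm\varpi_{L^2(\R^n)}\ls\rho(t)^{-1}$. Cauchy--Schwarz in the primed variables finishes the case $d=2$.

If $d=3$, a convolution in $\xi_3$ remains. It is bounded as soon as the weighted Fourier transform of one factor lies in $L^1_{\xi_3}L^2_{\xi'}$. The $\sharp$ norm gives this: the part with $|\xi_3|\asymp2^j$ has $L^2$ norm $O(2^{-jk})$, and $k>1/2$. The same computation shows that $\hat g\in L^1$ when $r_2=n/2$.

For the $\sharp$ estimate, write $T_\tau(fg)-fg=T_\tau\big((f-T_{-\tau}f)g\big)+f\,(T_\tau g-g)$. Apply the first bound in the minimum to the first term, and the second bound to the second term.
\end{proof}

\subsection{Composition}

\begin{lem}\label{comp}
Let $\F$ be smooth and let $\br f^\sharp_{n/2,t}$ be small. Then $\norm{\F(x,f)g}^\sharp_{r,h}\ls\norm g^\sharp_{r,h}$ for $r\in\{0,n/2\}$ and $0\le h\le t$.
\end{lem}

\begin{proof}
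First let $r<1$, so that $r+s<1$. For $\tilde f$ small in $L^\infty$,
\[
|(\F(\cdot,\tilde f)g)(x)-(\F(\cdot,\tilde f)g)(x')|\ls|g(x)-g(x')|+|(\tilde fg)(x)-(\tilde fg)(x')|+|x-x'||g(x')|.
\]
The Slobodeckij form of the norm then gives $\norm{\F(\cdot,\tilde f)g}_{r,h}\ls\norm g_{r,h}+\norm{\tilde fg}_{r,h}$. By Lemma \ref{prod}, the right side is $\ls\norm g_{r,h}$ whenever $\tilde f$ is a convex combination of $f$ and $T_\tau f$.

Next, $T_\tau\F(\cdot,f)-\F(\cdot,f)$ is an average of terms $\F_1(\cdot,\tilde f)(T_\tau f-f)+\tau\F_2(\cdot,\tilde f)$, with such $\tilde f$ and with $\F_1,\F_2$ smooth. Lemma \ref{prod} also gives $\norm{(T_\tau f-f)g}_{r,h}\ls|\tau|^k\norm g^\sharp_{r,h}$. This proves the $\sharp$ estimate for $r<1$.

For $r=1$, use $\nabla(\F g)=\F\nabla g+\p_x\F\,g+\p_f\F\,g\nabla f$. The case $r=0$ applies to each term, and $\norm{g\nabla f}^\sharp_{0,h}\ls\norm g^\sharp_{1,h}\br{\nabla f}^\sharp_{0,t}$.
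\end{proof}

\subsection{Laplace multipliers}

The last lemma adapts the H\"older estimates of \cite{Lun} to norms that depend on the scale.

\begin{lem}\label{mult}
Let $\mathsf X,\mathsf Y$ be Banach spaces with families of norms satisfying \eqref{mod}. Let $\gamma<\gamma'$ and $h=\min\{1,1/|\lambda|\}$. Suppose that $\mathsf g(\lambda)\in\mathsf X$ and $m(\lambda):\mathsf Y\to\mathsf X$ are holomorphic on the sector $\{|\arg(\lambda+\gamma')|\le\pi/2+\vartheta\}$.
\begin{enumerate}
\item If $\norm{\mathsf g(\lambda)}_h\le h\rho(h)$, then $\mathsf g=\hat U$ with $U(0)=0$ and $\tn U_\gamma\ls1$.
\item If $\norm{m(\lambda)F}_h\le\norm F_h$ for all $F\in\mathsf Y$, then for every function $F(t)$ with $F(0)=0$ we have $m\hat F=\hat U$ with $U(0)=0$ and $\tn U_\gamma\ls\tn F_\gamma$. This estimate also holds on each interval $[0,T)$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{mod}, multiplication by $e^{\gamma t}$ identifies $\tn\cdot_\gamma$ with $\tn\cdot_0$ up to constants. So we may assume $\gamma=0<\gamma'$.

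For $t\le1$, invert the Laplace transform along the arc $|\lambda|=1/t$ and two rays. On this contour the norms at scales $h$ and $t$ differ by powers of $t|\lambda|$, which $e^{\lambda t}$ absorbs. For $t\ge1$, use the boundary of the sector.

In case (1) this gives $\norm{U(t)}_{\ut}+\ut\norm{U'(t)}_{\ut}\ls\rho(t)e^{-\gamma't}$. By \eqref{mod} and $2s<1/2$, this implies $\tn U_0\ls1$.

In case (2), let $K$ be the inverse transform of $m/\lambda$. In the same way,
\[
\norm{K(\tau)F}_{\underline\tau}\ls\norm F_{\underline\tau},\qquad\norm{K^{(j)}(\tau)F}_{\underline\tau}\ls\underline\tau^{-j}e^{-\gamma'\tau}\norm F_{\underline\tau}\quad(j=1,2).
\]
Let $\tn F_0=1$. Differentiating $\int_0^{t-\epsilon}K(t-t_1)F(t_1)\,dt_1$ and sending $\epsilon\to0$ shows that $U=\dt(K*F)$, whose transform is $m\hat F$, is given by
\[
U(t)=K(t)F(t)+\int_0^tK'(\tau)\big(F(t-\tau)-F(t)\big)\,d\tau.
\]
The part of the integral with $\tau\le\ut/2$ is bounded in $\norm\cdot_{\ut}$ by
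\[
\int_0^{\ut}(\ut/\tau)^s\tau^{-1}\rho(t)(\tau/\ut)^{2s}\,d\tau\ls\rho(t).
\]
The other terms obey the same bound, because $\norm{F(t_1)}_{\ut}\ls(\ut/\underline{t_1})^s\rho(t)$ for $t_1\le t$. Thus $\norm{U(t)}_{\ut}\ls\rho(t)$. This also controls the increments with $h\ge\ut/8$.

Now let $h<\ut/8$ and $t'\in[t-h,t]$. We rewrite the formula for $U$ as
\begin{align*}
U(t')={}&K(t')F(t)+\int_0^{t-2h}K'(t'-t_1)\big(F(t_1)-F(t)\big)\,dt_1\\
&+K(t'-t+2h)\big(F(t')-F(t)\big)+\int_{t-2h}^{t'}K'(t'-t_1)\big(F(t_1)-F(t')\big)\,dt_1 .
\end{align*}
As above, the second line is $O(\rho(t)(h/\ut)^{2s})$ in $\norm\cdot_h$. The $t'$-derivative of the first line is bounded in $\norm\cdot_h$ by a multiple of
\[
\Big(\frac\ut h\Big)^{1/2}\frac{\rho(t)}\ut+\int_{2h}^{\ut}\Big(\frac\tau h\Big)^{1/2}\frac{\rho(t)}{\tau^2}\Big(\frac\tau\ut\Big)^{2s}d\tau\ls\frac{\rho(t)}h\Big(\frac h\ut\Big)^{2s}.
\]
Hence $\norm{U(t)-U(t-h)}_h\ls\rho(t)(h/\ut)^{2s}$. Only the values of $F$ on $[0,t]$ were used.
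\end{proof}

\begin{thebibliography}{99}
\bibitem{Ang} S. Angenent, Nonlinear analytic semiflows, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 115 (1990).
\bibitem{Beale} J. T. Beale, Large-time regularity of viscous surface waves, \emph{Arch. Rational Mech. Anal.} 84 (1984).
\bibitem{Finn} R. Finn, \emph{Equilibrium Capillary Surfaces}, Springer, 1986.
\bibitem{GKLMS} M. V. Gnann, H. Kn\"upfer, K. M. Lam, N. Masmoudi, J. Sauer, Stokes flow in a wedge with a moving contact point: well-posedness with a fixed contact angle and Navier slip, arXiv:2611.22008.
\bibitem{GT18} Y. Guo, I. Tice, Stability of contact lines in fluids: 2D Stokes flow, \emph{Arch. Ration. Mech. Anal.} 227 (2018).
\bibitem{GT} Y. Guo, I. Tice, Stability of contact lines in fluids: 2D Navier--Stokes flow, \emph{J. Eur. Math. Soc.} 26 (2024); arXiv:2010.15713.
\bibitem{GTWYZ} Y. Guo, I. Tice, L. Wu, X. Yang, Y. Zheng, Global well-posedness of contact lines: 2D Navier--Stokes flow, arXiv:2407.17895.
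\bibitem{GTY} Y. Guo, I. Tice, X. Yang, Asymptotic stability of capillary surfaces in three dimensions, arXiv:2611.40143.
\bibitem{KK} N. D. Kopachevsky, S. G. Krein, \emph{Operator Approach to Linear Problems of Hydrodynamics}, Vol. 2, Birkh\"auser, 2003.
\bibitem{LM} J.-L. Lions, E. Magenes, \emph{Non-Homogeneous Boundary Value Problems and Applications}, Vol. I, Springer, 1972.
\bibitem{Lun} A. Lunardi, \emph{Analytic Semigroups and Optimal Regularity in Parabolic Problems}, Birkh\"auser, 1995.
\bibitem{MTV} M. Mitrea, M. Taylor, A. Vasy, Lipschitz domains, domains with corners, and the Hodge Laplacian, \emph{Comm. Partial Differential Equations} 30 (2005).
\bibitem{PSZ} J. Pr\"uss, G. Simonett, R. Zacher, On convergence of solutions to equilibria for quasilinear parabolic problems, \emph{J. Differential Equations} 246 (2009).
\bibitem{RE} W. Ren, W. E, Boundary conditions for the moving contact line problem, \emph{Phys. Fluids} 19 (2007).
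\bibitem{Sch} B. Schweizer, A well-posed model for dynamic contact angles, \emph{Nonlinear Anal.} 43 (2001).
\bibitem{Sn} I. Ya. \v Sne\u\i berg, Spectral properties of linear operators in interpolation families of Banach spaces, \emph{Mat. Issled.} 9 (1974).
\bibitem{TW} I. Tice, L. Wu, Dynamics and stability of sessile drops with contact points, \emph{J. Differential Equations} 272 (2021).
\bibitem{Wat} K. Watanabe, Local well-posedness of incompressible viscous fluids in bounded cylinders with $90^\circ$-contact angle, arXiv:2008.05617.
\bibitem{Y1} X. Yang, Global dynamic stability of contact lines in fluids: 2-D droplet problem, arXiv:2602.16164.
\bibitem{Y2} X. Yang, Global well-posedness of sessile drop problem: 2D Navier--Stokes flow, arXiv:2606.22384.
\bibitem{Y3} X. Yang, Linear stability and Jacobi kernels of three-dimensional sessile drops, arXiv:2607.07024.
\bibitem{ZT} Y. Zheng, I. Tice, Local well posedness of the near-equilibrium contact line problem in 2-dimensional Stokes flow, \emph{SIAM J. Math. Anal.} 49 (2017).
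\end{thebibliography}

\end{document}
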